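\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[unicode]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\tn}[1]{\mathopen{|\!|\!|}#1\mathclose{|\!|\!|}}
\DeclareMathOperator{\dist}{dist}

\title{The closed subalgebra problem for Banach algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an infinite-dimensional Banach algebra without non-trivial closed
subalgebras. To our knowledge no such example with jointly continuous
multiplication was known, even outside the class of normed algebras. In fact, on
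any finite set of non-zero elements of our algebra, polynomials with scalar
coefficients approximate arbitrarily prescribed values. The construction combines
C.~Read's method of heads and tails, in the form used for Fréchet spaces by
M.~Goliński and A.~Przestacki, with interpolation at algebraically independent
points.
\end{abstract}

\textit{Generators} $\cdot$
\textit{Radical Banach algebras} $\cdot$
\textit{Invariant subspaces}

\section{Introduction}
Let $A$ be a complex Banach algebra of dimension greater than one. By the closed
subalgebra problem we mean the question whether $A$ has to contain a closed
subalgebra $B$ with $0\subsetneq B\subsetneq A$. A counterexample is an algebra
generated by every one of its non-zero elements. Such an algebra is commutative
and has no non-trivial closed ideals (see \cite{Esterle} for the closed ideal
problem). Moreover, multiplication by any of its non-zero elements is an operator
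without non-trivial closed invariant subspaces.

Operators without invariant subspaces on Banach spaces go back to P.~Enflo
\cite{Enflo} and C.~Read \cite{Read84,Read85}. Read also found a quasinilpotent
example \cite{Read97}. E.~Gallardo-Gutiérrez and Read \cite{GR} constructed an
operator $T$ on $\ell_1$ such that $\varphi(T)$ has no non-trivial invariant
subspace for any non-constant analytic germ $\varphi$. Very recently the invariant
subspace problem was solved in the negative for the Hilbert space \cite{Hilbert},
see also \cite{Badea}. In these results polynomials in a given operator act linearly
on the unknown vector. In the subalgebra problem the unknown vector is itself
substituted into the polynomial.

Outside the Banach setting, A.~Atzmon \cite{Atzmon} constructed a complete
commutative locally convex algebra without non-trivial closed ideals. The closest
earlier result we know of is due to W.~Żelazko \cite{Zelazko}. He obtained an
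algebra without proper closed subalgebras in the class of semitopological algebras,
where the multiplication is only required to be separately continuous.

Our starting point is the construction, by M.~Goliński and A.~Przestacki
\cite{GP}, of an operator without invariant subspaces on $C^\infty(\mathbb{R})$
(see also \cite{Golinski,Menet}). Following Read, they split a vector into a head
and a tail, and solve a finite-dimensional problem for the head by polynomials
bounded by a constant $D_n$. Only then do they continue the construction, in such
a way that a factor $1/D_n$ is gained on the tails when passing from a stronger
seminorm to a weaker one. We will see that in an algebra this gain can be used
without leaving the stronger norm, provided that the tail is squared.

In this paper we construct an infinite-dimensional commutative radical Banach
algebra $A$ without non-trivial closed subalgebras. We prove more: if
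$f_1,\dots,f_k\in A$ are distinct and non-zero, then the vectors
$(P(f_1),\dots,P(f_k))$, where $P$ runs over the complex polynomials without
constant term, are dense in $A^k$. The main difficulty lies in the passage from
ideals to subalgebras. A truncated polynomial divides every polynomial of higher
order, whereas the powers of $z^2$ span only even polynomials. All proofs are
self-contained.

\section{Preliminaries}
All algebras are complex. A Banach algebra is generated by $f$ if the elements
$P(f)$, where $P$ is a polynomial with $P(0)=0$, are dense in it. The Kronecker
symbol is denoted by $\delta_{ij}$.

\subsection{Polynomials}
Let $\Pol_d\subset\CC[z]$ be the space of polynomials of degree less than $d$, and
let $[g]_d$ be the sum of the terms of $g$ of degree less than $d$. With the
\emph{truncated product} $[gh]_d$ the space $\Pol_d$ is the algebra $\CC[z]/(z^d)$.
Ideals of $\Pol_d$ always refer to this product. Unless stated otherwise, $gh$ and
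$P(g)$ stand for the ordinary product and composition of polynomials.

For $g=\sum_i g_iz^i$ and $r>0$ we put
\[
  |g|_r=\sum_i|g_i|r^i.
\]
This norm is submultiplicative and dominates $|g(\zeta)|$ for $|\zeta|\le r$. It is
equal to $|g(r\,\cdot)|_1$. Moreover,
\begin{equation}\label{eq:scale}
  r^{s-1}|g|_1\le |g|_r \qquad\text{for $g\in\Pol_s$ and $0<r\le1$.}
\end{equation}

\subsection{Points in general position}
Polynomials of low degree separate almost all points of a large generic set.

\begin{lemma}\label{lem:generic}
Let $k\ge1$, $K\ge2$ and $N>4kK+1$ be integers, and let $\Omega=\{1,\dots,N-1\}$.
Let $\omega_0=0$ and let $\omega_i\in\CC$, $i\in\Omega$, be algebraically independent
over $\QQ$. Then there is $\sigma>0$ with the following property. If
$p_1,\dots,p_k,q_2,\dots,q_k\in\Pol_K$ satisfy
\[
  p_1(0)=0,\qquad |p_1|_1=1,\qquad |p_j|_1\le1,\qquad |q_j|_1=1\qquad(2\le j\le k),
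\]
then there is $E\subset\Omega$ with at most $4kK$ elements such that for all
$i\in\Omega\setminus E$ the numbers
\begin{equation}\label{eq:generic}
  |p_1(\omega_i)-p_j(\omega_l)|\quad(1\le j\le k,\ 0\le l<N,\ l\ne i),
  \qquad |q_j(\omega_i)|\quad(2\le j\le k)
\end{equation}
are not smaller than $\sigma$.
\end{lemma}
\begin{proof}
Fix such a system of polynomials. Let $F$ be the field generated over $\QQ$ by their
coefficients, of which there are at most $2kK$. Let $Z$ be the set of those
$i\in\Omega$ for which $\omega_i$ is algebraic over $F$. For $i,l\in\Omega\setminus Z$
write $i\sim l$ if $\omega_i$ is algebraic over $F(\omega_l)$. By the exchange
property of algebraic dependence this is an equivalence relation. If it has $v$
classes, then the transcendence degree of $F(\omega_1,\dots,\omega_{N-1})$ over $\QQ$
is at most $2kK+v$. Hence $N-1-v\le2kK$.

Let $E$ be the union of $Z$ and of all classes with more than one element. It has at
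most $2(N-1-v)\le4kK$ elements. If $i\in\Omega\setminus E$ and $l\ne i$, then
$\omega_i$ is transcendental over $F(\omega_l)$. Since $p_1$ is non-constant and
$q_j\ne0$, none of the numbers \eqref{eq:generic} vanishes.

Now take the minimum of the numbers \eqref{eq:generic} over all
$i\in\Omega\setminus E$, and then the maximum over all sets $E$ with at most $4kK$
elements. This is a continuous function of the system, and we have shown that it is
positive. The systems form a compact set, so the function has a positive minimum.
\end{proof}

\section{The strategy}
We first reduce the problem to an inequality.

\begin{proposition}\label{prop:strategy}
Let $A$ be a Banach algebra generated by an element $z$. Assume that for every
$k\ge1$, all distinct non-zero $f_1,\dots,f_k\in A$ and every $\beta>0$ there are an
index $j_0$ and a polynomial $P$ with $P(0)=0$ such that
\begin{equation}\label{eq:strategy}
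  \|P(f_j)-\delta_{jj_0}z\|_A\le\beta\qquad(1\le j\le k).
\end{equation}
Then $A^k$ is generated by $(f_1,\dots,f_k)$ whenever $f_1,\dots,f_k$ are distinct
and non-zero.
\end{proposition}
\begin{proof}
We use induction on $k$. Let $B$ be the closed subalgebra of $A^k$ generated by
$(f_1,\dots,f_k)$. One index $j_0$, say $j_0=1$, works for arbitrarily small $\beta$.
Thus $(z,0,\dots,0)\in B$ and $A\times\{0\}^{k-1}\subset B$. This settles the case
$k=1$. If $k>1$, then $(0,f_2,\dots,f_k)\in B$, and
$\{0\}\times A^{k-1}\subset B$ by the inductive hypothesis.
\end{proof}

Let us explain informally how \eqref{eq:strategy} will be obtained for $k=1$. As in
\cite{Enflo}, our space is a completion of a space of polynomials. We will have two
norms $\|\cdot\|\le\tn{\cdot}$, and $A$ will be complete in the stronger one. For
every $n$, an element $f$ of its unit ball splits into a head $h\in\Pol_{d_n}$ and a
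tail $t$ with $\|t\|\le1/D_n$. The norms satisfy $\tn{t^2}\le4\|t\|\,\tn{t}$, so for
large $D_n$ the last term in
\[
  P(h+t)=P(h)+P'(h)t+t^2(\dots)
\]
is negligible. We therefore need a polynomial $P$ such that $P(h)$ is close to $z$ and
$P'(h)$ is close to $0$.

If heads were functions on a finite set in general position, Hermite interpolation
would provide $P$. However, an algebra of functions on a finite set contains
idempotents, and these survive small perturbations. For this reason our norm will
also measure the size of a polynomial on a small disc containing the finite set.
Interpolation then works for all heads which are not too close to a certain ideal.
It remains to arrange that the heads of a non-zero $f$ stay away from these ideals.

The ideals are generated by polynomials $x_{n,m}$. For fixed $m$ they are the partial
sums of a divergent series, and they stay within $2^{3-m}$ of $z$. Such series, one
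for each accuracy, are used for operators in \cite{GRos}, following \cite{Read89}.
The index $m$ used in the $n$-th step is prescribed by the sequence
\[
  (m_n)_{n\ge2}=(1,1,2,1,2,3,1,2,3,4,\dots),
\]
which plays the role of the sequence $(N_n)$ of \cite{GP}. It satisfies $m_n<n$ and
takes every positive integer value infinitely often.

In the next proposition and in the rest of the paper we write
\[
  H_n=\Pol_{d_n},\qquad \eta_n=2^{-n}D_{n-1}^{-2}.
\]
For $m,j\ge1$ we denote by $I_{n,m,j}$ the ideal of $H_n$ generated by
$[x_{n,m}^j]_{d_n}$ and $x_{n,1},\dots,x_{n,m-1}$. Distances are always measured in the
norm $\|\cdot\|$.

\begin{proposition}\label{prop:main}
There exist
\begin{itemize}
\item integers $d_n$ and numbers $D_n$ with $d_1=2$, $D_1=1$ and, for $n\ge2$,
      $d_n\ge2d_{n-1}$ and $D_n\ge\max\{2D_{n-1},n^{d_n}\}$;
\item a norm $\|\cdot\|$ on $\CC[z]$ which is equal to $|\cdot|_1$ on $H_1$;
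\item linear projections $R_n$ of $H_n$ onto $H_{n-1}$, $n\ge2$;
\item polynomials $x_{n,m}\in H_n$, $n,m\ge1$, with $x_{n,m}(0)=0$, and with
      $x_{n,m}=z$ if $n=1$ or $m>n$,
\end{itemize}
such that the following conditions hold for every $n\ge2$.
\begin{enumerate}[label=\textup{(P\arabic*)},leftmargin=3em]
\item\label{P1} $\|[gh]_{d_n}\|\le(2-2^{1-n})\|g\|\|h\|$ for $g,h\in H_n$.
\item\label{P2} $\|gh-[gh]_{d_{n-1}}\|\le\eta_n\|g\|\|h\|$ for $g,h\in H_{n-1}$, and
      $\|z^{d_{n-1}}\|\le\eta_n$.
\item\label{P3} $\|g\|=\|R_ng\|+\|g-R_ng\|$ and $(R_ng)(0)=g(0)$ for $g\in H_n$.
\item\label{P4} $\|x_{n,m}-x_{n-1,m}\|\le2^{1-m}/D_{n-1}$ for all $m$.
\item\label{P5} If $m\le n$, $j\ge1$ and $g\in I_{n,m,j}$, then
      \begin{align*}
        \dist(R_ng,I_{n-1,m,j})&\le\eta_n\|g\|,\\
        \dist(R_ng,I_{n-1,m,j+1})&\le2^{m+3}D_{n-1}\bigl(\|g-R_ng\|+\eta_n\|g\|\bigr).
      \end{align*}
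\item\label{P6} Let $1\le k\le n$, $h_0=0$, and let $h_1,\dots,h_k\in H_n$ satisfy
      \begin{equation}\label{eq:good}
        h_j(0)=0,\qquad\|h_j\|\le1,\qquad
        \dist(h_i-h_j,I_{n,m_n+1,1})\ge\frac{1}{nD_{n-1}}\qquad(0\le i<j\le k).
      \end{equation}
      Then there are $j_0\in\{1,\dots,k\}$ and a polynomial $P$ with $P(0)=0$ such
      that for $1\le j\le k$
      \begin{gather}
        \|[P(h_j)]_{d_n}-\delta_{jj_0}x_{n,m_n}\|\le\eta_n,\qquad
        \|[P'(h_j)]_{d_n}\|\le\eta_n,\label{eq:P6a}\\
        \max\{|P|_8,\ |P(h_j)|_4,\ |P'(h_j)|_4\}\le D_n/n.\label{eq:P6b}
      \end{gather}
\end{enumerate}
\end{proposition}
The proof is by induction on $n$ and occupies Sections
\ref{sec:norm}--\ref{sec:parameters}. The later sections use only the statement.

\section{Construction of the norm}\label{sec:norm}
The objects with index $1$ are given, and \ref{P1} holds for $n=1$ as well. Fix
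$n\ge2$. Assume that the norm on $H_{n-1}$ and all objects with smaller indices have
been chosen. Put
\[
  d=d_{n-1},\qquad H=H_{n-1},\qquad x_m=x_{n-1,m},\qquad \kappa=2-2^{2-n},
\]
\[
  e=d+1,\qquad J=(e+n)^2,\qquad N=dJ^n,\qquad a_m=dJ^{n-m}\quad(1\le m\le n).
\]
Since $e\ge3$ and $n\ge2$, we have
\begin{equation}\label{eq:J}
  J\ge e^2+2e,\qquad J\ge e+3n+2,\qquad J>4n.
\end{equation}
By \ref{P4} and the growth of the numbers $D_i$ we have $\|x_m\|\le3$ for all $m$.

\subsection{New variables}\label{sub:variables}
In this subsection $H$ carries the truncated product. Consider the
finite-dimensional algebra
\[
  G=H[X_1,\dots,X_n]/(X_1^J,\dots,X_n^J)
\]
and put $W_m=X_m-x_m$ and $\tau_m=2^{-m}/D_{n-1}$. Every element of
$H[X_1,\dots,X_n]$ has a unique expansion $\sum_\alpha h_\alpha W^\alpha$, where
$\alpha$ is a multi-index and $h_\alpha\in H$. We define its norm to be
$\sum_\alpha\|h_\alpha\|\tau^\alpha$ and give $G$ the quotient seminorm. The $W_m$ are
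nilpotent in $G$, so only finitely many monomials $W^\alpha$ are non-zero in $G$. Hence
every linear functional on $G$ is bounded, and the quotient seminorm is a norm. By
\ref{P1} it satisfies $\|pq\|\le\kappa\|p\|\|q\|$.

Since $x_m^d=0$, the element $X_m^e=(W_m+x_m)^e$ is a multiple of $W_m^2$, and so is
$X_m^J$. Therefore the constant coefficient and the coefficient of $W_m$ in the
expansion depend only on the class $p\in G$. We denote them by $Sp$ and
$\partial_mp$. The map $S\colon G\to H$ is a homomorphism which is the identity on
$H$, and
\begin{equation}\label{eq:leibniz}
  SX_i=x_i,\qquad\partial_mX_i=\delta_{mi},\qquad
  \partial_m(pq)=Sp\,\partial_mq+\partial_mp\,Sq.
\end{equation}
The definition of the quotient norm shows that it extends the norm of $H$ and that
\begin{equation}\label{eq:Gnorm}
  \|p\|=\|Sp\|+\|p-Sp\|,\qquad \tau_m\|\partial_mp\|\le\|p-Sp\|,\qquad
  \|X_m-x_m\|\le\tau_m.
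\end{equation}

\subsection{Identification of \texorpdfstring{$G$}{G} with a space of polynomials}
The following gluing of nilpotent chains is of the same kind as
\cite[Lemma 2.4]{Badea}. For $\varepsilon>0$ define $y_1,\dots,y_n\in\Pol_N$ by
\[
  z^d=\varepsilon y_n,\qquad y_m^J=\varepsilon y_{m-1}\quad(2\le m\le n).
\]
Then $y_m=M_mz^{a_m}$ for some $M_m>0$, and $[y_1^J]_N=0$. Every integer $0\le s<N$
has a unique expansion
\begin{equation}\label{eq:digits}
  s=i+\alpha_1a_1+\dots+\alpha_na_n,\qquad0\le i<d,\quad0\le\alpha_m<J.
\end{equation}
Hence $z^iX^\alpha\mapsto z^iy^\alpha$, with $i$ and $\alpha$ in this range, defines a
linear bijection of $G$ onto $\Pol_N$ which is the identity on $H$. We use it to
transfer the norm and the maps $S$, $\partial_m$ to $\Pol_N$. The product of $G$ will
now be denoted by $*$.

We compare the two products on the basis vectors $z^iy^\alpha$ and
$z^{i'}y^{\alpha'}$. They agree if $i+i'<d$ and $\alpha_m+\alpha'_m<J$ for all $m$.
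Otherwise the product $*$ is zero, while the truncated product is either zero or a
basis vector multiplied by a positive integer power of $\varepsilon$. The norm,
written in this basis, does not depend on $\varepsilon$. So we can fix $\varepsilon$
so small that
\begin{equation}\label{eq:glue}
  \|z^d\|\le\eta_n\qquad\text{and}\qquad
  \|[pq]_N-p*q\|\le\eta_n\|p\|\|q\|\quad\text{for $p,q\in\Pol_N$.}
\end{equation}
For $p,q\in H$ we have $[pq]_N=pq$ and $p*q=[pq]_d$, so this gives \ref{P2}. With
$\kappa'=\kappa+\eta_n$ we also get
\begin{equation}\label{eq:kappa}
  \|[pq]_N\|\le\kappa'\|p\|\|q\|,\qquad|p(0)|\le\kappa'\|p\|\qquad(p,q\in\Pol_N),
\end{equation}
where the second inequality is the first one for $q=z^{N-1}$.

\subsection{The norm on \texorpdfstring{$H_n$}{Hn}}
Put
\[
  \mu=m_n,\qquad K=a_{\mu+1},\qquad b=eK,\qquad a=a_\mu=JK.
\]
Note that $K<b<a\le N/J$. Let $\omega_0=0$ and fix algebraically independent numbers
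$\omega_1,\dots,\omega_{N-1}$ of modulus $1/2$. They exist because the circle is
uncountable. The last parameter of the norm is a large integer $\Lambda\ge N$. We set
\[
  r=2^{-\Lambda},\qquad d_n=N\Lambda.
\]
Until the end of Section \ref{sec:parameters} the letter $c$ denotes positive
constants which may change from line to line. They may depend on everything chosen
before $\Lambda$, but not on $\Lambda$ and not on the polynomials being estimated. For
instance,
\begin{equation}\label{eq:equiv}
  \|h\|\le c|h|_1\quad\text{and}\quad|h|_1\le c\|h\|\qquad\text{for $h\in\Pol_N$.}
\end{equation}

For $g\in\CC[z]$ let $\pi g\in\Pol_N$ be the polynomial which agrees with $g$ at the
points $r\omega_0,\dots,r\omega_{N-1}$. The formula
\[
  \nu(g)=\|\pi g\|+r^{-b}|g-\pi g|_r
\]
defines an auxiliary norm on $\CC[z]$ which extends the norm of $\Pol_N$. We define
\[
  \|g\|=\nu(g)\quad\text{and}\quad R_ng=S\pi g\qquad\text{for $g\in H_n$.}
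\]
Condition \ref{P3} follows from \eqref{eq:Gnorm} and from the fact that both $\pi$ and
$S$ preserve the constant term.

\begin{lemma}\label{lem:nu}
For every polynomial $g$ the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $l\ge0$ and $z^l$ divides $g$, then $|\pi g|_r\le c\,2^{-l}|g|_r$.
\item If $0\le s\le b$, then $|g-[g]_s|_r\le cr^s\nu(g)$. In particular
      $|g|_r\le c\,\nu(g)$.
\item If $z^{d_n}$ divides $g$, then $\nu(g)\le cr^{-b}|g|_r$.
\item If $s\ge N$, then $\nu(z^s)\le cr$.
\end{enumerate}
\end{lemma}
\begin{proof}
The polynomial $(\pi g)(r\,\cdot)$ takes the value $g(r\omega_i)$ at $\omega_i$. Thus
\[
  |\pi g|_r\le c\max_i|g(r\omega_i)|\le c|g|_{r/2},
\]
which gives (a). For (b) we use \eqref{eq:equiv}:
\[
  |g-[g]_s|_r\le r^s|\pi g|_1+|g-\pi g|_r\le cr^s\|\pi g\|+r^b\nu(g).
\]
By \eqref{eq:scale}, \eqref{eq:equiv} and (a), every $g$ divisible by $z^l$ satisfies
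\[
  \nu(g)\le c\bigl(r^{1-N}2^{-l}+r^{-b}\bigr)|g|_r.
\]
This implies (c), since $2^{-d_n}=r^N$. It also implies (d), since $|z^s|_r\le r^N$ and
$b<N$.
\end{proof}

\begin{proposition}\label{prop:product}
For $g_1,g_2\in H_n$ we have $\|[g_1g_2]_{d_n}\|\le(\kappa'+cr)\|g_1\|\|g_2\|$.
\end{proposition}
\begin{proof}
Write $g_i=h_i+u_i$ with $h_i=\pi g_i$, so that $\|g_i\|=\|h_i\|+\nu(u_i)$. By
\eqref{eq:kappa}, \eqref{eq:equiv} and Lemma \ref{lem:nu}(d),
\[
  \nu(h_1h_2)\le(\kappa'+cr)\|h_1\|\|h_2\|.
\]
The products $h_1u_2$, $u_1h_2$ and $u_1u_2$ vanish at all points $r\omega_i$. Since
$|h_i|_r\le|h_i(0)|+r|h_i|_1\le(\kappa'+cr)\|h_i\|$, we get
\[
  \nu(h_1u_2)\le(\kappa'+cr)\|h_1\|\nu(u_2),\qquad
  \nu(u_1h_2)\le(\kappa'+cr)\nu(u_1)\|h_2\|,\qquad
  \nu(u_1u_2)\le r^b\nu(u_1)\nu(u_2).
\]
Altogether $\nu(g_1g_2)\le(\kappa'+cr)\|g_1\|\|g_2\|$.

It remains to estimate $w=g_1g_2-[g_1g_2]_{d_n}$. The polynomials $h_1h_2$, $u_1$ and
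$u_2$ have degree less than $d_n$. Hence $w$ is the part of degree at least $d_n$ of
\[
  (g_1-g_1(0))u_2+(h_2-h_2(0))u_1.
\]
Lemma \ref{lem:nu}(b) with $s=1$ gives $|w|_r\le cr^{b+1}\|g_1\|\|g_2\|$. By Lemma
\ref{lem:nu}(c) we obtain $\nu(w)\le cr\|g_1\|\|g_2\|$.
\end{proof}

\subsection{The polynomials \texorpdfstring{$x_{n,m}$}{x(n,m)}}
For $\mu<m\le n$ we put $x_{n,m}=y_m$. For $m\le\mu$ we replace $y_m$ by a nearby
polynomial which vanishes at $0$ to a much higher order. Let $s_m=a_m-b-1\ge1$ and
\[
  x_{n,m}=z^{s_m\Lambda}v_m,
\]
where $v_m\in\Pol_{N-1}$ is determined by $x_{n,m}(r\omega_i)=y_m(r\omega_i)$ for
$1\le i<N$. The degree of $x_{n,m}$ is less than $(s_m+1)\Lambda\le d_n$, and
$\pi x_{n,m}=y_m$. Interpolation at $\omega_1,\dots,\omega_{N-1}$ gives
\[
  |v_m|_r\le c\max_{1\le i<N}|v_m(r\omega_i)|=cM_m(r/2)^{a_m-s_m\Lambda}.
\]
Therefore $|x_{n,m}|_r\le cr^{a_m}2^{s_m\Lambda}=cr^{b+1}$. As also
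$|y_m|_r\le cr^{b+1}$, we conclude that
\begin{equation}\label{eq:xy}
  \|x_{n,m}-y_m\|\le cr\qquad(1\le m\le n).
\end{equation}

\section{The properties of the projection \texorpdfstring{$R_n$}{Rn}}
In this section we prove \ref{P5}. For $m\le n$ and $j\ge1$ let $V_{m,j}$ be the ideal
of $G$ generated by
\[
  X_m^j,\qquad X_1,\dots,X_{m-1},\qquad X_1^e,\dots,X_n^e.
\]
We regard it as a subspace of $\Pol_N$.

\begin{lemma}\label{lem:derivation}
If $p\in V_{m,j}$, then $Sp\in I_{n-1,m,j}$ and
\[
  \dist(Sp,I_{n-1,m,j+1})\le6\cdot2^mD_{n-1}\|p-Sp\|.
\]
\end{lemma}
\begin{proof}
In this proof all products are taken in $G$. We claim that
\[
  Sp\in I_{n-1,m,j}\qquad\text{and}\qquad j\,Sp-x_m\partial_mp\in I_{n-1,m,j+1}.
\]
By linearity it is enough to consider multiples of the generators, for which we use
\eqref{eq:leibniz}.
\begin{enumerate}
\item If $p=X_m^jq$, then $Sp=x_m^jSq$ and
      $j\,Sp-x_m\partial_mp=-x_m^{j+1}\partial_mq$.
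\item If $p=X_iq$ with $i<m$, then both $Sp$ and $\partial_mp$ are multiples of $x_i$.
\item If $p=X_i^eq$, then $p$ is a multiple of $W_i^2$ and $Sp=\partial_mp=0$.
\end{enumerate}
This proves the claim. Thus the distance in question is at most
$\|x_m\partial_mp\|\le6\|\partial_mp\|$, and \eqref{eq:Gnorm} completes the proof.
\end{proof}

\begin{lemma}\label{lem:shadow}
If $m\le n$, $j\ge1$ and $g\in I_{n,m,j}$, then $\dist(\pi g,V_{m,j})\le cr\|g\|$.
\end{lemma}
\begin{proof}
For $j>e$ we have $I_{n,m,j}\subset I_{n,m,e}$ and $V_{m,j}=V_{m,e}$, so we may assume
that $j\le e$. Consider the expansion \eqref{eq:digits} of an exponent $s<N$. If
$s\ge ja_m$, then $\alpha_m\ge j$ or $\alpha_i\ge1$ for some $i<m$. If $m<n$ and
$(j-1)a_m+ea_{m+1}\le s<ja_m$, then $\alpha_{m+1}\ge e$. In both situations
$z^s\in V_{m,j}$. We distinguish two cases.
\begin{enumerate}
\item Let $m>\mu$ and $s=ja_m$. Then $s\le b<\Lambda$, and all generators of
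      $I_{n,m,j}$ are divisible by $z^s$. Hence $[\pi g]_s=-[g-\pi g]_s$, and by
      \eqref{eq:scale}
      \[
        |[\pi g]_s|_1\le r^{1-s}|g-\pi g|_r\le r^{1-s+b}\|g\|\le r\|g\|.
      \]
\item Let $m\le\mu$ and $s=js_m$. For $i<m$ we have $s_i\ge Js_m$, so all generators
      of $I_{n,m,j}$ are divisible by $z^{s\Lambda}$. By \eqref{eq:scale} and Lemma
      \ref{lem:nu}(a),(b),
      \[
        |[\pi g]_s|_1\le r^{1-s}|\pi g|_r\le cr^{1-s}2^{-s\Lambda}|g|_r\le cr\|g\|.
      \]
      Moreover $b+1\le(e+1)a_{m+1}$, so \eqref{eq:J} gives
      \[
        s-(j-1)a_m=a_m-j(b+1)\ge\bigl(J-e(e+1)\bigr)a_{m+1}\ge ea_{m+1}.
      \]
\end{enumerate}
In both cases $\pi g-[\pi g]_s\in V_{m,j}$, and $\|[\pi g]_s\|\le cr\|g\|$ by
\eqref{eq:equiv}.
\end{proof}

\begin{corollary}\label{cor:P5}
Condition \ref{P5} holds if $\Lambda$ is large enough.
\end{corollary}
\begin{proof}
For large $\Lambda$, Lemma \ref{lem:shadow} provides for every $g\in I_{n,m,j}$ an
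element $p\in V_{m,j}$ with $\|\pi g-p\|\le\eta_n\|g\|$. By \eqref{eq:Gnorm} both $S$
and $\mathrm{id}-S$ are contractions. Hence
\[
  \|R_ng-Sp\|\le\eta_n\|g\|,\qquad
  \|p-Sp\|\le\|\pi g-R_ng\|+\eta_n\|g\|\le\|g-R_ng\|+\eta_n\|g\|.
\]
Both inequalities in \ref{P5} now follow from Lemma \ref{lem:derivation}.
\end{proof}

\section{Interpolation}
We now solve the finite-dimensional problem for the heads.

\begin{proposition}\label{prop:interpolation}
Let $\Lambda$ be large enough, let $1\le k\le n$ and let $h_1,\dots,h_k\in H_n$ satisfy
\eqref{eq:good}. Then there are an index $j_0$ and a polynomial $P$ with $P(0)=0$ such
that
\[
  \|[P(h_j)]_{d_n}-\delta_{jj_0}x_{n,\mu}\|\le cr,\qquad
  \|[P'(h_j)]_{d_n}\|\le cr\qquad(1\le j\le k).
\]
The degree of $P$ is at most $3nN$. For fixed $\Lambda$ the coefficients of $P$ are
bounded independently of $h_1,\dots,h_k$.
\end{proposition}
\begin{proof}
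\emph{Rescaling.} For $g\in H_n$ put $\lambda(g)=|[g]_K|_r$. Let $g=h_i-h_j$, where
$0\le i,j\le k$ and $i\ne j$. The ideal $I_{n,\mu+1,1}$ contains
$y_{\mu+1}=M_{\mu+1}z^K$, hence it contains $g-[g]_K$. So
$\|[g]_K\|\ge1/(nD_{n-1})$ by \eqref{eq:good}. From \eqref{eq:scale}, \eqref{eq:equiv}
and Lemma \ref{lem:nu}(b) we get
\begin{equation}\label{eq:lambda}
  r^{K-1}/c\le\lambda(g)\le c,\qquad|g-[g]_K|_r\le cr^K\le cr\lambda(g).
\end{equation}
After renumbering we may assume that $\lambda=\lambda(h_1)$ is the largest of the
numbers $\lambda(h_j)$, and we take $j_0=1$. Put
\[
  \hat h_j(\zeta)=\frac{h_j(r\zeta)}{\lambda},\qquad
  p_j(\zeta)=\frac{[h_j]_K(r\zeta)}{\lambda}\quad(1\le j\le k),\qquad
  q_j(\zeta)=\frac{[h_1-h_j]_K(r\zeta)}{\lambda(h_1-h_j)}\quad(2\le j\le k).
\]
By \eqref{eq:lambda} we have $|\hat h_j-p_j|_1\le cr$. In particular
$|\hat h_j|_1\le2$ for large $\Lambda$. Since $4kK<a\le N/J$ by \eqref{eq:J}, Lemma
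\ref{lem:generic} applies to the polynomials $p_j$ and $q_j$. It gives a set
$E\subset\Omega$ and a number $\sigma>0$, the latter independent of $\Lambda$ and of
$h_1,\dots,h_k$.

\emph{The nodes.} Put $\xi_{j,l}=\hat h_j(\omega_l)$ for $1\le j\le k$ and $0\le l<N$.
Let $i\in\Omega\setminus E$ and let $\Lambda$ be large. For $l\ne i$ and all $j$ we have
\[
  |\xi_{1,i}-\xi_{j,l}|\ge\sigma-cr\ge\sigma/2.
\]
For $j\ne1$, \eqref{eq:lambda} applied to $g=h_1-h_j$ gives
\[
  |\xi_{1,i}-\xi_{j,i}|=\frac{|g(r\omega_i)|}{\lambda}
  \ge\frac{\lambda(g)}{\lambda}(\sigma-cr)\ge r^K/c.
\]
Hence the polynomial
\[
  \ell_i(\zeta)=\prod_{(j,l)\ne(1,i)}\frac{\zeta-\xi_{j,l}}{\xi_{1,i}-\xi_{j,l}}
\]
is well defined. Only $k-1$ of its denominators can be smaller than $\sigma/2$ in
modulus, so $|\ell_i|_1\le cr^{-kK}$. It takes the value $1$ at $\xi_{1,i}$ and the
value $0$ at all the other nodes, some of which may coincide.

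\emph{The polynomial $P$.} We modify $y_\mu=M_\mu z^a$ so that it vanishes at the
exceptional points. Let
\[
  \tilde y=M_\mu z^{a-\#E}\prod_{i\in E}(z-r\omega_i)\in\Pol_N.
\]
As $\#E<a$, we have $\tilde y(r\omega_l)=0$ for $l\in E\cup\{0\}$. Moreover
$|\tilde y|_r\le cr^a$ and $|\tilde y-y_\mu|_1\le cr$. By \eqref{eq:equiv} and
\eqref{eq:xy},
\begin{equation}\label{eq:ytilde}
  \|\tilde y-x_{n,\mu}\|\le cr.
\end{equation}
Define
\[
  Q=\sum_{i\in\Omega\setminus E}\tilde y(r\omega_i)\bigl(3\ell_i^2-2\ell_i^3\bigr),
  \qquad P(\zeta)=Q(\zeta/\lambda).
\]
The degree of $Q$ is at most $3kN$, and $|Q|_1\le cr^{a-3kK}$. Together with
\eqref{eq:lambda} this gives the last two assertions of the proposition. Since
$(3\ell_i^2-2\ell_i^3)'=6\ell_i(1-\ell_i)\ell_i'$, for all $j$ and $l$ we have
\[
  Q(\xi_{j,l})=\delta_{j1}\tilde y(r\omega_l),\qquad Q'(\xi_{j,l})=0.
\]
In particular $P(0)=Q(\xi_{1,0})=0$.

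\emph{The estimates.} Let $u$ be one of the polynomials $P(h_j)-\delta_{j1}\tilde y$ and
$P'(h_j)$. We have just seen that $u$ vanishes at all points $r\omega_l$, that is,
$\pi u=0$. Furthermore
\[
  |P(h_j)|_r=|Q(\hat h_j)|_1\le cr^{a-3kK},\qquad
  |P'(h_j)|_r=\lambda^{-1}|Q'(\hat h_j)|_1\le cr^{a-3kK-K}.
\]
By \eqref{eq:J} we have $a-3kK-K-b=(J-3k-1-e)K\ge1$, so $|u|_r\le cr^{b+1}$. Hence
$\nu(u)\le cr$, and $\nu(u-[u]_{d_n})\le cr$ by Lemma \ref{lem:nu}(c). Thus
$\|[u]_{d_n}\|\le cr$. An application of \eqref{eq:ytilde} finishes the proof.
\end{proof}

\section{Choosing the parameters}\label{sec:parameters}
We can now complete the inductive step. The number $\eta_n$ is determined by
$D_{n-1}$, and $J$, $\varepsilon$ and the points $\omega_i$ were fixed in Section
\ref{sec:norm}. It remains to choose $\Lambda$ and then $D_n$.

\begin{proof}[Proof of Proposition \ref{prop:main}]
Conditions \ref{P2} and \ref{P3} were verified in Section \ref{sec:norm}. We fix
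$\Lambda$ so large that Corollary \ref{cor:P5} and Proposition \ref{prop:interpolation}
apply, and that the quantities $cr$ in Proposition \ref{prop:product}, in \eqref{eq:xy}
and in Proposition \ref{prop:interpolation} do not exceed $\eta_n$. This gives \ref{P5}
and \eqref{eq:P6a}. Condition \ref{P1} holds because
$\kappa+2\eta_n\le2-2^{1-n}$. For $m\le n$, \eqref{eq:Gnorm} and \eqref{eq:xy} yield
\[
  \|x_{n,m}-x_{n-1,m}\|\le\tau_m+\eta_n\le2\tau_m,
\]
which is \ref{P4}. For $m>n$ this condition is trivial.

Now that $\Lambda$ is fixed, the polynomials $P$ of Proposition
\ref{prop:interpolation} and the polynomials $h_j$ range over bounded subsets of
finite-dimensional spaces. Hence the left-hand side of \eqref{eq:P6b} is bounded. We
choose $D_n\ge\max\{2D_{n-1},n^{d_n}\}$ so large that \eqref{eq:P6b} holds. In every
step the norm was extended without being changed, so in the end it is defined on
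$\bigcup_nH_n=\CC[z]$.
\end{proof}

\section{Continuity of the multiplication}
From now on we fix objects as in Proposition \ref{prop:main}. Any two polynomials and
their product lie in $H_n$ for large $n$, so \ref{P1} gives
\begin{equation}\label{eq:weak}
  \|gh\|\le2\|g\|\|h\|\qquad(g,h\in\CC[z]).
\end{equation}
Let $\rho_n\colon\CC[z]\to H_n$ be the projection which is equal to
$R_{n+1}R_{n+2}\cdots R_l$ on $H_l$ for $l>n$. Then $\rho_n\rho_l=\rho_{\min\{n,l\}}$,
and by \ref{P3}
\begin{equation}\label{eq:blocks}
  \|g\|=\|\rho_1g\|+\sum_{i\ge2}\|\rho_ig-\rho_{i-1}g\|.
\end{equation}
It follows that $\rho_n$ and $\mathrm{id}-\rho_n$ are contractions and that
$\|g-\rho_ng\|=\dist(g,H_n)$. We define the second norm by
\[
  \tn{g}=\|g\|+\sup_{n\ge1}D_n\dist(g,H_n).
\]
By \eqref{eq:blocks}, $\rho_n$ and $\mathrm{id}-\rho_n$ are contractions for this norm
too. Clearly $\tn{1}=\tn{z}=1$ and
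\begin{equation}\label{eq:onHn}
  \tn{g}\le2D_{n-1}\|g\|\qquad(g\in H_n,\ n\ge2).
\end{equation}
The next inequality is of the Leibniz type familiar from differential seminorms
\cite{BC}.

\begin{proposition}\label{prop:tame}
For all polynomials $g$ and $h$ we have
\[
  \tn{gh}\le2\tn{g}\,\|h\|+2\|g\|\,\tn{h}\le4\tn{g}\,\tn{h}.
\]
\end{proposition}
\begin{proof}
Write $gh=(g-\rho_ng)h+\rho_ng\,(h-\rho_nh)+\rho_ng\,\rho_nh$. By \eqref{eq:weak} and
\ref{P2},
\[
  \dist(gh,H_n)\le2\dist(g,H_n)\|h\|+2\|g\|\dist(h,H_n)+\eta_{n+1}\|g\|\|h\|.
\]
We multiply by $D_n$, use $D_n\eta_{n+1}\le1$, take the supremum over $n$ and add
\eqref{eq:weak}.
\end{proof}

\begin{lemma}\label{lem:values}
For all $n,m\ge1$ we have $\tn{z^{d_n}}\le1/D_n$ and $\tn{x_{n,m}-z}\le2^{3-m}$.
\end{lemma}
\begin{proof}
Since $z^{d_n}\in H_{n+1}$, \eqref{eq:onHn} and \ref{P2} give
$\tn{z^{d_n}}\le2D_n\eta_{n+1}\le1/D_n$. For $1\le l<n$, \ref{P4} yields
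\[
  \|x_{n,m}-x_{l,m}\|\le\sum_{i>l}\frac{2^{1-m}}{D_{i-1}}\le\frac{2^{2-m}}{D_l}.
\]
As $x_{1,m}=z$ and $x_{l,m}-z\in H_l$, each of the two summands in the definition of
$\tn{x_{n,m}-z}$ is at most $2^{2-m}$.
\end{proof}

Consider the completion of $\CC[z]$ with respect to $\tn{\cdot}$, and let $A$ be the
closure of $z\CC[z]$ in it. With the norm $4\tn{\cdot}$, the space $A$ is an
infinite-dimensional commutative Banach algebra generated by $z$. Since
$\tn{z^{d_n}}\le n^{-d_n}$, the generator is quasinilpotent, so $A$ is radical.

The projections $\rho_n$, the norm $\|\cdot\|$ (a priori as a seminorm) and the above
estimates extend to the completion by continuity. For $f\in A$ we have
$(\rho_nf)(0)=0$ by \ref{P3}. The projections are uniformly bounded and converge to the
identity on polynomials. Hence
\begin{equation}\label{eq:little}
  D_n\|f-\rho_nf\|\le\tn{f-\rho_nf}\longrightarrow0\qquad(f\in A).
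\end{equation}
In particular, if $\|f\|=0$, then $\rho_nf=0$ for all $n$ and $f=0$.

\section{Heads}
We show that the heads of a non-zero element eventually stay away from the ideals
which occur in \eqref{eq:good}.

\begin{proposition}\label{prop:heads}
If $0\ne f\in A$ and $m\ge1$, then
\[
  \liminf_{n\to\infty}D_{n-1}\dist(\rho_nf,I_{n,m,1})>0.
\]
\end{proposition}
\begin{proof}
We may assume that $\|f\|\le1$. Put $\Delta_n(m,j)=\dist(\rho_nf,I_{n,m,j})$. Let
$n\ge\max\{m,2\}$ and let $g\in I_{n,m,j}$ be a point nearest to $\rho_nf$. Then
\[
  \|g\|\le2,\qquad\|\rho_{n-1}f-R_ng\|\le\Delta_n(m,j),\qquad
  \|g-R_ng\|\le\|f-\rho_{n-1}f\|+\Delta_n(m,j).
\]
Therefore \ref{P5} gives
\begin{align}
  \Delta_{n-1}(m,j)&\le\Delta_n(m,j)+2\eta_n,\label{eq:down}\\
  \Delta_{n-1}(m,j+1)&\le\Delta_n(m,j)
  +2^{m+3}D_{n-1}\bigl(\|f-\rho_{n-1}f\|+\Delta_n(m,j)+2\eta_n\bigr).\label{eq:up}
\end{align}
Let $\gamma_l=2\sum_{i>l}\eta_i$, so that $\gamma_l\le2^{1-l}/D_l$. We claim that the
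following conditions on a pair $(m,j)$ are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\liminf_n\Delta_n(m,j)=0$;
\item $\Delta_l(m,j)\le\gamma_l$ for all $l\ge m$;
\item $\liminf_nD_{n-1}\Delta_n(m,j)=0$.
\end{enumerate}
Indeed, iterating \eqref{eq:down} we get $\Delta_l(m,j)\le\Delta_n(m,j)+\gamma_l$ for
$n\ge l\ge m$, so (i) implies (ii). The implications from (ii) to (iii) and from (iii)
to (i) are clear. Call such a pair \emph{bad}. We have to show that $(m,1)$ is not bad.

If $(m,j)$ satisfies (iii), then by \eqref{eq:up} and \eqref{eq:little} the pair
$(m,j+1)$ satisfies (i). So if $(m,1)$ is bad, then $(m,j)$ is bad for every $j$, and
\[
  \Delta_l(m,j)\le\gamma_l\qquad\text{for all $l\ge m$ and all $j\ge1$.}
\]
For a given $l$ take $j=d_l$. Then $[x_{l,m}^j]_{d_l}=0$. If $m>1$, this means that
$I_{l,m,j}=I_{l,m-1,1}$. Thus $\Delta_l(m-1,1)\le\gamma_l$ for all $l\ge m$, and the
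pair $(m-1,1)$ is bad. Repeating the argument we arrive at $m=1$. In this case
$I_{l,1,d_l}=\{0\}$, so $\|\rho_lf\|\le\gamma_l$ for all $l$. Hence $f=0$, a
contradiction.
\end{proof}

\section{Tails}
The bound \eqref{eq:P6b} allows us to neglect everything except the linear term in the
tail.

\begin{proposition}\label{prop:tails}
Let $n\ge2$, let $f\in A$ satisfy $\tn{f}\le1$ and put $h=\rho_nf$. If $P$ is a
polynomial with $\max\{|P|_8,|P(h)|_4,|P'(h)|_4\}\le D_n/n$, then
\[
  \tn{P(f)-[P(h)]_{d_n}}\le4\tn{[P'(h)]_{d_n}}+\frac6n.
\]
\end{proposition}
\begin{proof}
Put $t=f-h$. We have $\tn{h}\le1$, $\tn{t}\le1$ and, by \eqref{eq:little},
$\|t\|\le1/D_n$. Proposition \ref{prop:tame} gives
\[
  \tn{t^2}\le4\|t\|\,\tn{t}\le\frac4{D_n}.
\]
Consequently $\tn{h^{i-l}t^l}\le4^{i-1}/D_n$ for $2\le l\le i$. By the binomial formula
$\tn{f^i-h^i-ih^{i-1}t}\le8^i/D_n$ for all $i\ge1$. Hence
\[
  \tn{P(f)-P(h)-P'(h)t}\le\frac{|P|_8}{D_n}\le\frac1n.
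\]
By Lemma \ref{lem:values} we have $\tn{z^i}\le4^{i-d_n}/D_n$ for $i\ge d_n$. Thus
$\tn{g-[g]_{d_n}}\le|g|_4/D_n$ for every polynomial $g$. Applying this to $P(h)$ and
$P'(h)$ we get
\[
  \tn{P(h)-[P(h)]_{d_n}}\le\frac1n,\qquad
  \tn{P'(h)t}\le4\tn{P'(h)}\le4\tn{[P'(h)]_{d_n}}+\frac4n.
\]
It remains to add the three estimates.
\end{proof}

\section{The algebra \texorpdfstring{$A$}{A} has no non-trivial closed subalgebras}
We now put heads and tails together.

\begin{theorem*}
There exists an infinite-dimensional commutative radical Banach algebra $A$ which has no
non-trivial closed subalgebras. Moreover, if $f_1,\dots,f_k\in A$ are distinct and
non-zero and $g_1,\dots,g_k\in A$ are arbitrary, then there are complex polynomials
$P_i$ without constant term such that
\[
  \lim_{i\to\infty}P_i(f_j)=g_j\qquad(1\le j\le k).
\]
\end{theorem*}
\begin{proof}
Let $A$ be the algebra constructed above. For $k=1$ the second assertion says that
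every non-zero element generates $A$, so it contains the first one. Thus it suffices to
verify the assumption of Proposition \ref{prop:strategy}.

Let $f_1,\dots,f_k\in A$ be distinct and non-zero, and put $f_0=0$. Multiplying all
these elements by the same positive number, which only rescales the variable of $P$, we
may assume that $\tn{f_j}\le1$. Fix $m\ge1$. By Proposition \ref{prop:heads}, applied
to the non-zero elements $f_i-f_j$, for all large $n$ we have
\[
  \dist(\rho_nf_i-\rho_nf_j,I_{n,m+1,1})\ge\frac1{nD_{n-1}}\qquad(0\le i<j\le k).
\]
Take such an $n$ with $n\ge k$ and $m_n=m$. The heads $h_j=\rho_nf_j$ satisfy
\eqref{eq:good}. Let $j_0$ and $P$ be given by \ref{P6}. From \eqref{eq:P6a} and
\eqref{eq:onHn} we obtain
\[
  \tn{[P(h_j)]_{d_n}-\delta_{jj_0}x_{n,m}}\le2^{1-n},\qquad
  \tn{[P'(h_j)]_{d_n}}\le2^{1-n}.
\]
By \eqref{eq:P6b}, Proposition \ref{prop:tails} and Lemma \ref{lem:values}, for
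$1\le j\le k$ we have
\begin{align*}
  \tn{P(f_j)-\delta_{jj_0}z}
  &\le\tn{P(f_j)-[P(h_j)]_{d_n}}+\tn{[P(h_j)]_{d_n}-\delta_{jj_0}x_{n,m}}+\tn{x_{n,m}-z}\\
  &\le5\cdot2^{1-n}+\frac6n+2^{3-m}.
\end{align*}
The number $m$ was arbitrary, and $m_n=m$ for infinitely many $n$. Hence the right-hand
side can be made as small as we wish, which proves \eqref{eq:strategy}.
\end{proof}

\begin{corollary}
The algebra $A$ has the following properties.
\begin{enumerate}
\item For every non-zero $f\in A$ the operator $g\mapsto fg$ on $A$ has no non-trivial
      closed invariant subspaces.
\item The only continuous algebra endomorphisms of $A$ are zero and the identity.
\end{enumerate}
\end{corollary}
\begin{proof}
A closed subspace invariant under multiplication by $f$ is invariant under
multiplication by every element of the closed subalgebra generated by $f$, which is
$A$. So it is a closed subalgebra, and therefore it is trivial.

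Let $\theta$ be a continuous endomorphism. If $\theta(z)\notin\{0,z\}$, then there are
polynomials $P_i$ without constant term such that $P_i(z)\to0$ and
$\theta(P_i(z))=P_i(\theta(z))\to z$. This contradicts the continuity of $\theta$. Thus
$\theta(z)=0$ or $\theta(z)=z$, and $z$ generates $A$.
\end{proof}

\end{document}
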